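\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\QED}{\quad\mbox{\rule[-1.5pt]{6pt}{10pt}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\begin{flushleft}
{\Large\bf Asymptotic estimates for the ratio of \\
consecutive Dirichlet eigenvalues}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{8mm}

\noindent
Let $\kappa_n$ be the supremum of the Dirichlet eigenvalue ratio
$\lambda_{m+1}/\lambda_m$ over all bounded open sets in $\R^n$ and all
$m$. The classical bound is $\kappa_n\le 1+4/n$. According to the
Payne--P\'olya--Weinberger conjecture, $\kappa_n$ is the ratio
$\lambda_2/\lambda_1$ of a ball, which is
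$1+4/n-(7.85\ldots)\,n^{-5/3}+O(n^{-2})$. We prove that
$\kappa_n\le 1+4/n-6.5\,n^{-5/3}$ for all large $n$. This determines the
order of the second term of $\kappa_n$ and gives more than 82 per cent
of its conjectured coefficient. The conjecture itself is not proved.
\vspace{8mm}

\section{Introduction}

The eigenvalues $\lambda_1\le\lambda_2\le\dots$ of the Dirichlet
Laplacian on a bounded open set $\Omega\subset\R^n$ cannot be spaced
arbitrarily. The widest possible relative gap is described by
$$
\kappa_n:=\sup_{\Omega}\,\sup_{m\ge1}\,
\frac{\lambda_{m+1}(\Omega)}{\lambda_m(\Omega)}\,.
$$
Payne, P\'olya and Weinberger \cite{PPW} showed that $\kappa_2\le3$, and
Thompson \cite{T} carried their argument over to any dimension. If
$j_\mu$ denotes the first positive zero of the Bessel function $J_\mu$,
one has
\begin{equation}\label{classical}
K_n:=\frac{j_{n/2}^2}{j_{n/2-1}^2}\,\le\,\kappa_n\,\le\,1+\frac4n\,,
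\end{equation}
where $K_n$ is the ratio $\lambda_2/\lambda_1$ of a ball. The
conjecture that $\kappa_n=K_n$ goes back to these two papers; see
\cite{A} for its history.

Later work has followed two lines. Ashbaugh and Benguria proved the
sharp bound $\lambda_{m+1}/\lambda_m\le K_n$ for $m=1$ by
symmetrization \cite{AB1}, and for $m=2,3$ by applying that result to
nodal domains \cite{AB2,AB3}. Higher eigenfunctions need not have
enough nodal domains for this argument, and He, Tang and Zhang
\cite{HTZ} have recently disproved the stronger conjecture
$\lambda_{2m}/\lambda_m\le K_n$ which it suggests. The second line
consists of the commutator inequalities of Hile and Protter, Yang, and
Harrell and Stubbe \cite{HP,Y,HS}. They hold for every $m$, but they
return the value $1+4/n$ when the first $m$ eigenvalues coincide. In
high dimensions, (\ref{classical}) is the best published estimate of
$\kappa_n$ that we know of.

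The two sides of (\ref{classical}) differ by a quantity of order
$n^{-5/3}$. Our aim is to show that $1+4/n-\kappa_n$ has exactly this
order, and to locate its coefficient between $6.5$ and $7.86$. No
restriction is put on the index or on the shape of $\Omega$. In
Section~2 we reduce the upper bound, in any dimension $n\ge3$, to two
conditions on functions of one variable. In Section~3 we check them for
large $n$, where they become numerical inequalities for the Airy
function.

The proof is variational. The radial profile of the trial function is a
quotient of Bessel functions, as in \cite{AB1}. The difficulty is that
the trial function has to be orthogonal to $m$ eigenfunctions, while the
centre--of--mass argument of \cite{W,AB1} deals with only one. We
therefore use spinor--valued functions and replace Brouwer's theorem by
the nontriviality of the Bott class. The matrix which appears in this
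step is a version of the localizer of \cite{BD,L}, and the use of
$K$--theory to force low eigenvalues is familiar from \cite{VW}. Spinors
carry an additional angular energy. This is why our coefficient falls
short of the conjectured one, as Remark~\ref{loss} explains.

\section{A radial criterion}

Let $n\ge3$ and put
$$
\nu:=\frac n2-1\,,\qquad \theta:=\frac{n+1}{n-1}\,.
$$
Functions of the radius $r$ will also be regarded as functions of
$t=\ln r$, and a dot denotes the derivative in $t$. If
$f(r)=r^{-\nu}\psi(t)$ is real, Lipschitz, and compactly supported in
$(0,\infty)$, then
\begin{equation}\label{Q}
\int_0^\infty(f'^2-f^2)\,r^{n-1}dr
=\int_\R\left(\dot\psi^2+(\nu^2-r^2)\psi^2\right)dt=:Q[\psi]\,.
\end{equation}
We shall often use the following identity. If $p>0$ solves
$\ddot p=Vp$ on an interval $I$, then
\begin{equation}\label{gsr}
\int_I(\dot\psi^2+V\psi^2)\,dt
=\int_I p^2\left(\frac{d}{dt}\frac{\psi}{p}\right)^2dt
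+\left[\frac{\dot p}{p}\,\psi^2\right]_{\partial I}.
\end{equation}

\begin{theorem}\label{criterion}
Let $\gamma>0$, $\,0<\rho<j_\nu$, and $h(r):=\gamma r^2-(n-1)$. Suppose
that
\begin{equation}\label{cond1}
\int_0^\rho h(r)\,J_\nu(r)^2\,\frac{dr}{r}\,\ge\,0
\end{equation}
and that
\begin{equation}\label{cond2}
Q[\psi]+\frac{n-1}{2}\int_{\ln\rho}^\infty h\,\psi^2\,dt\,\ge\,0
\end{equation}
for all real $\psi\in C_0^\infty(\R)$. Then $\kappa_n\le1+\gamma$.
\end{theorem}

We need three auxiliary results. The first rests on a classical fact
from topology \cite{ABS}. For even $k$ there are Hermitian matrices
$\Gamma_1,\dots,\Gamma_{k-1}$ of size $N=2^{k/2-1}$ with
$\Gamma_i\Gamma_j+\Gamma_j\Gamma_i=2\delta_{ij}$, and the restriction of
$$
B(y):=\sum_{j=1}^{k-1}y_j\Gamma_j+iy_k
$$
to the sphere $S^{k-1}$ generates the stable homotopy group
$\pi_{k-1}(GL(\infty,\C))\cong\mathbb{Z}$. Direct sums of matrices
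correspond to sums in this group. Hence for every $m\ge1$ the map
$I_m\otimes B:\,S^{k-1}\to GL(mN,\C)$ is not homotopic to a constant.

We take $k=n$ for even $n$ and $k=n+1$ for odd $n$. For $x\in\R^n$ we
put $e(x):=B(x)$ and $e(x):=B(x,0)$, respectively. In both cases
\begin{equation}\label{clifford}
e(x)=\sum_{j=1}^n x_je_j\,,\qquad e_i^*e_j+e_j^*e_i=2\delta_{ij}\,,
\end{equation}
so $e(\omega)$ is unitary for $|\omega|=1$. For odd $n$ it is also
Hermitian.

By a {\em profile} we mean a Lipschitz function $g:[0,\infty)\to[0,1]$
which vanishes at $r=0$ and nowhere else, and equals one for all large
$r$. It defines a bounded Lipschitz matrix function
$$
G(x):=g(|x|)\,e(x/|x|)\,,\qquad G(0):=0\,.
$$

\begin{lemma}\label{centre}
Let $\Omega$ be bounded, let $L\subset L^2(\Omega)$ be a subspace of
finite dimension $m\ge1$, and let $g$ be a profile. Then there are
$c\in\R^n$ and a nonzero $u\in L\otimes\C^N$ such that $G(\cdot-c)u$ is
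orthogonal to $L\otimes\C^N$.
\end{lemma}
{\em Proof:} Let $D(c)$ be the compression to $L\otimes\C^N$ of
multiplication by $G(\cdot-c)$. It is a square matrix depending
continuously on $c$, and we have to show that it is singular for some
$c$. Since $\Omega$ is bounded,
$$
G(x-c)=-e(c/|c|)+O(|c|^{-1})\qquad\mbox{as } |c|\to\infty\,,
$$
uniformly in $x\in\Omega$. Consequently $(1+|c|)D(c)+I_m\otimes e(c)$ is
bounded on $\R^n$.

Suppose that $D(c)$ is always invertible, and define $M$ on $\R^k$ by
$$
M(c):=-(1+|c|)D(c)\quad(n\mbox{ even})\,,\qquad
M(c,\tau):=-(1+|c|)D(c)+i\tau\quad(n\mbox{ odd})\,.
$$
Then $M$ is invertible everywhere; for odd $n$ we use here that $D(c)$
is Hermitian. Thus the map $y\mapsto R^{-1}M(Ry)$ on $S^{k-1}$ is
homotopic to a constant in $GL(mN,\C)$ for every $R>0$. It differs from
the unitary matrix $I_m\otimes B(y)$ by $O(R^{-1})$, so for large $R$
the segment joining the two maps consists of invertible matrices. This
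makes $I_m\otimes B$ homotopic to a constant, a contradiction. \QED
\vspace{3mm}

The second lemma bounds the angular energy created by the factor
$e(\omega)$. It is a form of the usual decomposition of spinor--valued
spherical harmonics.

\begin{lemma}\label{angular}
Every $v\in C^\infty(S^{n-1};\C^N)$ satisfies
\begin{equation}\label{ang}
\|\nabla_S(ev)\|^2\,\le\,(n-1)\|v\|^2+\theta\,\|\nabla_Sv\|^2,
\end{equation}
where $\nabla_S$ is the gradient on the sphere and the norms are those
of $L^2(S^{n-1})$.
\end{lemma}
{\em Proof:} Let $T=-\Delta_S$. On the space ${\cal H}_\ell$ of
$\C^N$--valued spherical harmonics of degree $\ell$ it acts as
multiplication by $\tau_\ell:=\ell(\ell+n-2)$. Extend $v$ as a
homogeneous function of degree zero. Then
$\nabla_S\omega_j\cdot\nabla_Sv=\partial_jv$ and
$\sum_j\omega_j\partial_jv=0$ on the sphere. Together with
$T\omega_j=(n-1)\omega_j$ and (\ref{clifford}), this gives
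$$
e^*T(ev)=Tv+(n-1)v
-2\sum_{i<j}e_i^*e_j\,(\omega_i\partial_j-\omega_j\partial_i)v\,.
$$
The generators of rotations preserve each ${\cal H}_\ell$, and therefore
so does $e^*Te$. Both sides of (\ref{ang}) thus split into sums over
$\ell$, and we may assume that $v\in{\cal H}_\ell$.

In that case $ev$ is the restriction of a polynomial of degree $\ell+1$,
and $|ev|=|v|$. It follows that
$$
\|\nabla_S(ev)\|^2\le\tau_{\ell+1}\|v\|^2
=(\tau_\ell+2\ell+n-1)\|v\|^2.
$$
Finally, $2\ell\le 2\tau_\ell/(n-1)=(\theta-1)\tau_\ell$ for every
integer $\ell\ge0$. \QED

\begin{lemma}\label{radial}
Under the assumptions of Theorem~\ref{criterion} there is a profile $g$
such that
\begin{equation}\label{rad}
\int_0^\infty\!\left((gf)'^{\,2}
+\Big(\frac{n-1}{r^2}-1-\gamma\Big)g^2f^2\right)r^{n-1}dr
\,\le\,\theta\int_0^\infty\!(f'^2-f^2)\,r^{n-1}dr
\end{equation}
for all real $f\in C_0^\infty(0,\infty)$.
\end{lemma}
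{\em Proof: (a) The profile.} Put $p:=J_\nu(r)$ and
$P:=J_{\nu+1}(\sqrt{1+\gamma}\,r)$. Since $(\nu+1)^2=\nu^2+n-1$,
Bessel's equation reads
\begin{equation}\label{bessel}
\ddot p=(\nu^2-r^2)p\,,\qquad \ddot P=(\nu^2-r^2-h)P\,.
\end{equation}
The quotient $g_0:=P/p$ is a smooth function of $r\in[0,\rho]$, with
$g_0(0)=0$ and $g_0'(0)>0$. By (\ref{bessel}),
\begin{equation}\label{wronski}
p^2\dot g_0\,(t)=-\int_{-\infty}^{t}h\,g_0\,p^2\,dt'\,.
\end{equation}
The function $h$ is negative before its only positive zero $r_*$ and
positive after it, and (\ref{cond1}) forces $r_*<\rho$.

If $\dot g_0$ were positive on all of $(0,\rho]$, we would have
$hg_0\ge hg_0(r_*)$ there. Then (\ref{wronski}) and (\ref{cond1}) would
give $\dot g_0\le0$ at $r=\rho$, which is a contradiction. Hence
$\dot g_0$ has a first zero $r_0\in(0,\rho]$. The function $g_0$ is
positive and increasing on $(0,r_0]$, so (\ref{wronski}) shows that
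$r_0>r_*$. We define
$$
g(r):=\frac{g_0(\min\{r,r_0\})}{g_0(r_0)}\,,\qquad t_0:=\ln r_0\,.
$$

{\em (b) The inequality.} Write $f=r^{-\nu}\psi$. In view of (\ref{Q}),
we have to show that
$$
F:=\theta\,Q[\psi]-Q[g\psi]+\int_\R h\,g^2\psi^2\,dt\,\ge\,0\,.
$$
On $(-\infty,t_0)$ we apply (\ref{gsr}) twice: to $\psi$ with the
solution $p$, and to $g\psi$ with the solution $gp$, which is a multiple
of $P$. The quotient is $\psi/p$ in both cases. The two boundary terms
at $t_0$ agree, because $g=1$ and $\dot g=0$ there. On $(t_0,\infty)$ we
have $g=1$. Altogether,
$$
F=(\theta-1)\,Q[\psi]
+\int_{-\infty}^{t_0}(1-g^2)\,p^2
\left(\frac{d}{dt}\frac{\psi}{p}\right)^2dt
+\int_{t_0}^\infty h\,\psi^2\,dt\,.
$$
The middle term is nonnegative. Since $h\ge0$ on $[r_0,\rho]$, the last
one does not increase if $t_0$ is replaced by $\ln\rho$. As
$\theta-1=2/(n-1)$, the claim follows from (\ref{cond2}). \QED
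\vspace{3mm}

\noindent
{\em Proof of Theorem~\ref{criterion}:} Take the profile of
Lemma~\ref{radial}, and suppose first that
$u\in C_0^\infty(\R^n\setminus\{0\};\C^N)$. Because $e(\omega)$ is
unitary and independent of $r$,
$$
|Gu|=g|u|\,,\qquad
|\nabla(Gu)|^2=|\partial_r(gu)|^2+\frac{g^2}{r^2}\,|\nabla_S(eu)|^2 .
$$
We apply Lemma~\ref{angular} on each sphere $|x|=r$ and use $g\le1$.
This yields
\begin{align*}
\|\nabla(Gu)\|^2-(1+\gamma)\|Gu\|^2
\le{}&\int_{\R^n}\left(|\partial_r(gu)|^2
+\Big(\frac{n-1}{r^2}-1-\gamma\Big)g^2|u|^2\right)dx\\
&+\theta\int_{\R^n}\frac{|\nabla_Su|^2}{r^2}\,dx\,.
\end{align*}
Next we apply (\ref{rad}) on each ray to the real and imaginary parts of
the components of $u$. The first integral is then at most
$\theta\int(|\partial_ru|^2-|u|^2)\,dx$, and we obtain
\begin{equation}\label{key}
\|\nabla(Gu)\|^2-(1+\gamma)\|Gu\|^2\,\le\,
\theta\left(\|\nabla u\|^2-\|u\|^2\right).
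\end{equation}
The functions considered are dense in $H^1(\R^n;\C^N)$, and
multiplication by $G$ is bounded on this space. Hence (\ref{key}) holds
for all $u\in H^1(\R^n;\C^N)$.

Now let $\Omega$ and $m$ be given, and rescale $\Omega$ so that
$\lambda_m=1$. Let $L$ be the span of orthonormal eigenfunctions
belonging to $\lambda_1,\dots,\lambda_m$, extended by zero. Choose $c$
and $u$ according to Lemma~\ref{centre}; after a translation we may
assume $c=0$. Every component of $u$ lies in $L$, so the right side of
(\ref{key}) is nonpositive. Every component of $Gu$ belongs to
$H_0^1(\Omega)$ and is orthogonal to $L$. Therefore
$$
\lambda_{m+1}\|Gu\|^2\,\le\,\|\nabla(Gu)\|^2\,\le\,(1+\gamma)\|Gu\|^2.
$$
Since $|Gu|=g|u|$ does not vanish identically, we conclude that
$\lambda_{m+1}\le1+\gamma$. \QED

\begin{remark}\label{potential}
{\rm The same bound holds for the Dirichlet eigenvalues of $-\Delta+V$
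with any bounded $V\ge0$. Indeed, $V|Gu|^2\le\theta V|u|^2$, so the
potential energy can be added to the gradient terms on both sides of
(\ref{key}). The rest of the proof is unchanged.}
\end{remark}

\section{High dimensions}

Let $-a=-2.3381\ldots$ be the zero of the Airy function closest to the
origin, and put
$$
c_0:=8\cdot2^{1/3}\cdot\frac a3=7.855\ldots
$$
Our main result is the following.

\begin{theorem}\label{main}
There are $C$ and $n_0$ such that for all $n\ge n_0$
\begin{equation}\label{twosided}
1+\frac4n-\frac{c_0}{n^{5/3}}-\frac{C}{n^2}\,\le\,\kappa_n\,\le\,
1+\frac4n-\frac{6.5}{n^{5/3}}\,.
\end{equation}
\end{theorem}

\noindent
{\em Proof: (a) The lower bound.} This is just the value for the ball.
By \cite[9.5.14]{AS},
$j_\nu=\nu+\alpha\nu^{1/3}+\alpha'\nu^{-1/3}+O(\nu^{-1})$ with
$\alpha=2^{-1/3}a$ and a constant $\alpha'$. Hence
$j_{\nu+1}-j_\nu=1+\frac{\alpha}{3}\nu^{-2/3}+O(\nu^{-1})$, and
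$$
K_n=1+\frac2\nu\left(1-\frac{2\alpha}{3}\,\nu^{-2/3}\right)+O(\nu^{-2})
=1+\frac4n-\frac{c_0}{n^{5/3}}+O(n^{-2})\,.
$$

{\em (b) The upper bound.} We use Theorem~\ref{criterion} with
$$
\rho:=\nu e^{\varepsilon b}\,,\qquad
\gamma:=\frac{n-1}{\nu^2}\,e^{-2\varepsilon\sigma}\,,
$$
where
$$
\varepsilon:=(2\nu^2)^{-1/3}\,,\qquad b:=1.6\,,\qquad \sigma:=0.645\,.
$$
Since $\varepsilon=2^{1/3}(n-2)^{-2/3}$, we have
\begin{equation}\label{gamma}
\gamma=\frac4n-\frac{8\cdot2^{1/3}\,\sigma}{n^{5/3}}+O(n^{-2})\,,
\end{equation}
and $8\cdot2^{1/3}\sigma>6.501$. It is thus enough to verify the
assumptions of Theorem~\ref{criterion} for large $n$. We pass to the
variable $s$ defined by $r=\nu e^{\varepsilon s}$, in which
$$
h=(n-1)\left(e^{2\varepsilon(s-\sigma)}-1\right).
$$

We start with the behaviour of the Bessel function on this scale. The
function $p_n(s):=J_\nu(\nu e^{\varepsilon s})/J_\nu(\nu)$ solves
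$$
p_n''=-w_np_n\,,\qquad
w_n(s):=\frac{e^{2\varepsilon s}-1}{2\varepsilon}\,,
$$
and $w_n(s)\to s$ locally uniformly. For $s\le0$ we have $p_n>0$,
because $j_\nu>\nu$, and $0\le-w_n\le|s|$. Both $p_n$ and $p_n'$ tend to
zero at $-\infty$, so $p_n$ is convex, increasing, and at most one on
this half--line. For large $n$ we also have $-w_n\ge\frac12$ on
$(-\infty,-1]$, and the maximum principle gives
\begin{equation}\label{dominate}
0<p_n(s)\le e^{(s+1)/\sqrt2}\qquad\mbox{for } s\le-1\,.
\end{equation}
In particular, $p_n'(0)=\int_{-\infty}^0|w_n|\,p_n\,ds$ is bounded.
Along any subsequence on which it converges, $p_n$ converges locally in
$C^1$ to a solution of $p''=-sp$ which is bounded for $s\le0$ and equals
one at zero. There is only one such solution. Writing
$\phi(s):=\Ai(-s)$, we conclude that
\begin{equation}\label{airy}
p_n\to\phi/\phi(0)\qquad\mbox{in } C^1_{\rm loc}(\R)\,.
\end{equation}
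As $b<a$, it follows that $\rho<j_\nu$ for large $n$.

The only numerical input is given by the four values
\begin{align*}
\Ai(-1.6)&=0.42986\,, & \Ai'(-1.6)&=0.37854\,,\\
\Ai(0.31)&=0.27636\,, & \Ai'(0.31)&=-0.24430\,,
\end{align*}
each with an error below $10^{-5}$. They can be read from
\cite[Table~10.11]{AS} or computed from the Maclaurin series
\cite[10.4.2]{AS}. Since $b-2\sigma=0.31$, they imply
\begin{equation}\label{numbers}
0.880<y:=-\frac{\phi'(b)}{\phi(b)}<0.881\,,\qquad
-\frac{\Ai'(b-2\sigma)}{\Ai(b-2\sigma)}>0.883\,.
\end{equation}

Consider now condition (\ref{cond1}). Because
$h\ge2\varepsilon(n-1)(s-\sigma)$, it holds as soon as
$\int_{-\infty}^b(s-\sigma)p_n^2\,ds\ge0$. By (\ref{dominate}) and
(\ref{airy}) this is true for large $n$ if the corresponding integral
with $\phi$ is strictly positive. The equation $\phi''=-s\phi$ gives
$$
(s\phi^2+\phi'^2)'=\phi^2\,,\qquad
(s^2\phi^2+s\phi'^2-\phi\phi')'=3s\phi^2\,,
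$$
and therefore
\begin{equation}\label{mean}
\frac{\int_{-\infty}^b s\,\phi^2\,ds}{\int_{-\infty}^b\phi^2\,ds}
=\frac b3+\frac{y}{3(b+y^2)}>0.656>\sigma\,,
\end{equation}
as required.

It remains to check (\ref{cond2}). In the variable $s$, its left side
multiplied by $\varepsilon$ equals
$$
\int_{-\infty}^b(\psi'^2-w_n\psi^2)\,ds
+\int_b^\infty(\psi'^2+U_n\psi^2)\,ds\,,
$$
where
$$
U_n(s):=\frac{\varepsilon^2(n-1)^2}{2}
\left(e^{2\varepsilon(s-\sigma)}-1\right)-w_n(s)\,.
$$
We have
$\varepsilon^2(n-1)^2/2\ge2\nu^2\varepsilon^2=1/\varepsilon$. For
$s\ge b>\sigma$ and $4\varepsilon\sigma<1$ this gives
\begin{align*}
U_n(s)&\ge
\frac{e^{2\varepsilon s}(2e^{-2\varepsilon\sigma}-1)-1}{2\varepsilon}\\
&\ge\frac{(1+2\varepsilon s)(1-4\varepsilon\sigma)-1}{2\varepsilon}
=\mu^3s-2\sigma\,,\qquad \mu:=(1-4\varepsilon\sigma)^{1/3}.
\end{align*}
The function $q_n(s):=\Ai(\mu s-2\sigma\mu^{-2})$ solves
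$q_n''=(\mu^3s-2\sigma)q_n$, and it is positive on $[b,\infty)$ for
large $n$. We apply (\ref{gsr}) with $p_n$ to the left of $b$ and with
$q_n$ to the right of it. The sum of the two integrals is then at least
$$
\left(\frac{p_n'(b)}{p_n(b)}-\frac{q_n'(b)}{q_n(b)}\right)\psi(b)^2 .
$$
The bracket does not depend on $\psi$. By (\ref{airy}) and
(\ref{numbers}) it converges to
$$
-y-\frac{\Ai'(b-2\sigma)}{\Ai(b-2\sigma)}>0.002\,.
$$
Hence (\ref{cond2}) holds for large $n$, which finishes the proof. \QED

\begin{remark}\label{loss}
{\rm As $b$ increases to $a$, the quotient in (\ref{mean}) tends to
$a/3$, and $\sigma=a/3$ in (\ref{gamma}) is exactly the conjectured
coefficient $c_0$. Condition (\ref{cond1}) therefore loses nothing at
the order $n^{-5/3}$. What keeps $b$ away from $a$ is condition
(\ref{cond2}), which pays for the factor $\theta>1$ in
Lemma~\ref{angular}.}
\end{remark}

\section{Conclusions}

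Theorem~\ref{main} shows that the classical constant $1+4/n$ exceeds the
optimal one by a quantity of the same order as the ball predicts. The
threshold $n_0$ is independent of the domain and of the index, so the
estimate covers arbitrarily large clusters of eigenvalues. By
Remark~\ref{potential} it applies to Schr\"odinger operators with
nonnegative bounded potentials as well. We have not estimated $n_0$. In
a given dimension one can use Theorem~\ref{criterion} directly, since
its assumptions are one--dimensional.

We have not proved that $\kappa_n=K_n$, and our bounds also leave
undecided the following weaker form of the Payne--P\'olya--Weinberger
conjecture.

\begin{conjecture}
The optimal constants satisfy
$$
\lim_{n\to\infty}n^{5/3}\left(1+\frac4n-\kappa_n\right)=c_0\,.
$$
\end{conjecture}

By (\ref{twosided}), all limit points of this sequence lie in
$[6.5,\,c_0]$. Apart from the orthogonality provided by
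Lemma~\ref{centre}, our proof uses the spinor $u$ only through the
inequality $\|\nabla u\|^2\le\lambda_m\|u\|^2$. It ignores the fact
that all its components are built from solutions of scalar equations on
the same domain. This seems to us the natural place to look for the rest
of the coefficient.

\end{document}
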